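\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\C}{{\mathbb C}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calJ}{{\mathcal J}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\frA}{{\mathfrak A}}
\newcommand{\frB}{{\mathfrak B}}
\newcommand{\frm}{{\mathfrak m}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\der}{\partial}
\newcommand{\const}{\mathrm{const}}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\nor}[1]{\mathopen{:}#1\mathclose{:}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
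\numberwithin{equation}{section}

\begin{document}
\title[$\hbar$-expansion on symplectic surfaces]{
$\hbar$-expansion on symplectic surfaces:\\
topological recursion without a foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Topological recursion assigns free energies $F_g$ to a curve in a
holomorphic symplectic surface only after a foliation of the surface has
been chosen. A construction of $F_g$ that uses no foliation is
presented. Its input is a Riemann-Hilbert problem, namely an atlas of
Moyal charts glued by quantised canonical transformations. Its output is
a closed sum over graphs, which is shown to be the Taylor expansion of
holomorphic functions $F_g$ on the deformation space of the curve. The
construction applies to K3 surfaces, which have no regular foliation.
When the quantisation comes from a foliation, the $F_g$ are the free
energies of Eynard and Orantin, so the latter depend on the foliation
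only through the star product. Conversely, the graph sum is always
computed, to any given order in $\hbar$, by topological recursion with
sufficiently many arbitrarily placed ramification points. For a rational
curve the same sum gives a closed formula for the tau function of an
arbitrary solution of the $\hbar$-dependent KP hierarchy.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

There are two ways to compute the $\hbar$-expansion of a solution of the
KP hierarchy. Takasaki and Takebe \cite{TT} start from a quantised
canonical transformation $(f,g)$, regard it as the data of a
Riemann-Hilbert problem, and solve this problem order by order. Their
method reaches every solution, but they find its recursion relations too
complicated to use. The topological recursion of Eynard and Orantin
\cite{EO} starts from a curve with two functions $x$ and $y$, and it is
efficient. The last section of \cite{TT} describes the two methods as
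resting on different principles, and expects the difficulty of the first
to be unavoidable for general solutions.

Each method has something that the other lacks. The Riemann-Hilbert
problem treats all canonical coordinates alike, but in \cite{TT} it
concerns a rational curve only. Topological recursion works in every
genus, but it singles out the function $x$. In the geometric formulation
of Kontsevich and Soibelman \cite{KS}, \cite{CNST}, the curve $\Sigma$
lies in a holomorphic symplectic surface $S$, the free energies $F_g$
are functions on the deformation space of $\Sigma$, and the role of $x$
is played by a foliation of $S$. The $F_g$ have been expected from the
beginning to be symplectic invariants \cite{EO}. Much is known about the
exchange of $x$ and $y$ \cite{EO2}, \cite{swap}, \cite{swapKP}, and the
KP integrability of topological recursion is now proved \cite{rat},
\cite{np}. As far as we know, however, there has been no definition of
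the higher $F_g$ that does not start from a projection or a foliation.

We give such a definition by posing the Riemann-Hilbert problem on a
curve of any genus. A quantisation of $S$ produces a cocycle on $\Sigma$
with values in a group of formal differential operators. To any such
cocycle we attach a partition function. It is an explicit sum over
graphs, and we show that it depends only on the cohomology class of the
cocycle (Theorem~\ref{thm:Z}). We then prove that the partition
functions of nearby curves are the Taylor expansions of a single series
$\sum\hbar^{2g-2}F_g$, whose coefficients are holomorphic on the
deformation space (Theorem~\ref{thm:F}). This gives free energies of all
genera for curves on K3 surfaces, for example.

We next compare the result with topological recursion. Every foliation
defines a quantisation, and for this quantisation our $F_g$ are those of
Eynard and Orantin (Corollary~\ref{cor:fol}). This is the general form
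of symplectic invariance: a foliation enters topological recursion only
through its star product. There is also a converse
(Theorem~\ref{thm:univ}). Modulo any power of $\hbar$, the partition
function of any quantised surface is computed by topological recursion,
and the ramification points can be put anywhere if there are enough of
them. In this sense the two methods compared in \cite{TT} are the same.

Finally we return to the KP hierarchy. On the projective line the graph
sum expresses the tau function of an arbitrary solution in closed form
(Theorem~\ref{thm:KP}). Throughout the paper, series in $\hbar$ are
formal, and each $F_g$ is determined only up to an additive constant.

The guiding idea comes from physics. Aganagic, Dijkgraaf, Klemm,
Mari\~no and Vafa \cite{ADKMV} proposed to build higher genus amplitudes
by gluing a chiral boson with canonical transformations, which act
through the algebra $W_{1+\infty}$. Related proposals are made in
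\cite{DV}, \cite{DHS} and \cite{KO}. Our Ward identity is of the kind
familiar from the operator formalism on curves \cite{KNTY}. Graph sums
with weights similar to ours, and the Gaussian integral of
Section~\ref{sec:TR}, occur in the work on the $x$--$y$ swap
\cite{swap}, \cite{swapKP}.

Section~\ref{sec:review} collects notation and standard facts.
Section~\ref{sec:Z} constructs the partition function, and
Section~\ref{sec:F} the free energies. Section~\ref{sec:TR} treats
topological recursion, and Section~\ref{sec:KP} the KP hierarchy.
Section~\ref{sec:end} lists what is left open. A local lemma is proved
in Appendix~\ref{app:lemma}, and Appendix~\ref{app:ex} checks the
conventions on the Kontsevich model.

\section{Quantised surfaces and free bosons: review}
\label{sec:review}

Let $\Sigma$ be a compact connected Riemann surface of genus $\gamma$
with a canonical basis of cycles $\frA_l,\frB_l$. Let $B$ be the
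fundamental bidifferential with vanishing $\frA$-periods. We put
\[
 \varpi_l=\oint_{\frB_l}B,\qquad \theta_\nu=\sum_l\nu_l\varpi_l,
 \qquad\text{so that}\quad \oint_{\frA_l}\theta_\nu=2\pi i\nu_l .
\]
The prime form is needed only near the diagonal, where
\begin{equation}\label{E}
 \frac1{E(z,w)}=\frac{\sqrt{dz}\sqrt{dw}}{z-w}
 \exp\left(\frac12\int_w^z\!\!\int_w^z
 \Bigl(B-\frac{dz_1dz_2}{(z_1-z_2)^2}\Bigr)\right).
\end{equation}
The right hand side does not depend on the coordinate \cite{Fay}.

A finite set $P\subset\Sigma$ will be chosen, and $\Res$ denotes the sum
of the residues at $P$. We call a meromorphic differential {\em
normalised} if its poles lie in $P$ and its residues and $\frA$-periods
vanish. For normalised $\eta$ and $\eta'$ the bilinear relations give
\begin{equation}\label{bilinear}
 \eta(q)=\Res_z\,\eta(z)\int^zB(q,\cdot),\qquad
 \Res\,\eta\int\eta'=0 .
\end{equation}

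Let $\calD_k$ be the sheaf of holomorphic differential operators of
order at most $k$ acting on half-densities. If $x$ is a local
coordinate, $\der_x$ is the operator $f\sqrt{dx}\mapsto(df/dx)\sqrt{dx}$.
The Lie derivative along a vector field $v\,d/dz$ is
$\calL_v=v\der_z+v'/2$. We put
\[
 \calR=\prod_{m\geq0}\hbar^m\calD_m,\quad
 \frm=\prod_{m\geq1}\hbar^m\calD_m,\quad
 \frn=\prod_{m\geq1}\hbar^m\calD_{m+1},\quad G=\exp\frn .
\]
Thus $\calR$ is the algebra of formal series in $\hbar\der_z$ and
$\hbar$, and $\calR/\frm=\calO$. The Lie algebra $\frn$ is
pro-nilpotent, and the group $G$ acts on $\calR$ by conjugation. We also
use these objects with meromorphic or formal Laurent coefficients. The
order of the poles may then grow with the power of $\hbar$.

Let $D^\dagger$ be the formal adjoint of $D$ with $\hbar$ replaced by
$-\hbar$. An element $e^H\in G$, or its logarithm $H$, is called {\em
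even} if $H^\dagger=-H$. A {\em gluing datum} on $\Sigma$ is a \v Cech
cocycle $g_{ij}$ with values in $G$. It is even if all the $g_{ij}$ are.

\begin{lem}\label{lem:local}
Let $z$ be a coordinate on a disc or on a formal disc. Suppose that
$U,V\in\calR$ are fixed by $\dagger$ and satisfy $U\equiv z$,
$V\equiv0\pmod\frm$ and $[V,U]=\hbar$. Then
\[
 U=gzg^{-1},\qquad V=g\,\hbar\der_z\,g^{-1}
\]
for an even $g\in G$. It is unique up to a constant factor, and can be
chosen to depend holomorphically on parameters. On a disc, every
$\C[[\hbar]]$-algebra automorphism of $\calR$ that commutes with
$\dagger$ and induces the identity on $\calR/\frm$ is of the form
$\Ad g$ with $g$ even.
\end{lem}

The proof is given in Appendix~\ref{app:lemma}.

Let $S$ be a holomorphic symplectic surface. An {\em even quantisation}
$\calA$ of $S$ is a sheaf of algebras obtained as follows. Cover $S$ by
Darboux charts $(x_i,y_i)$. On each chart take $\calO[[\hbar]]$ with the
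Moyal product, $[y_i,x_i]=\hbar$. Glue these algebras by a cocycle of
isomorphisms $1+\hbar^2D'+\hbar^4D''+\cdots$, where $D',D'',\dots$ are
differential operators. The gluing maps are quantised canonical
transformations, written in Weyl ordering. The substitution
$\hbar\mapsto-\hbar$ is an anti-involution of $\calA$.

Let $\Sigma\subset S$ be a smooth compact curve. Linear symplectic maps
preserve the Moyal product. So we may assume that in the $i$-th chart
$\Sigma$ is a graph $y_i=\varphi_i'(x_i)$ over a disc $U_i$, and that
the $U_i$ form a good cover of $\Sigma$. Complete $\calA$ by the powers
of the kernel of $\calA\to\calO_\Sigma$. This kernel is generated by
$\hbar$ and $y_i-\varphi_i'(x_i)$. By repeated division, every element
of the completion is uniquely a series of Moyal products
$\sum f_{jk}(x_i)\hbar^j(y_i-\varphi_i')^k$. Hence
\begin{equation}\label{iota}
 \iota_i:\quad f(x_i)\mapsto f(x_i),\qquad
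 y_i\mapsto\varphi_i'(x_i)+\hbar\der_{x_i}
\end{equation}
identifies the completion with $\calR$ over $U_i$, and turns the
anti-involution into $\dagger$.

By Lemma~\ref{lem:local}, $\iota_i=\Ad g_{ij}\circ\iota_j$ with even
$g_{ij}\in G$. The products $g_{ij}g_{jk}g_{ki}$ are constants, and
their logarithms define a class in $H^2(\Sigma,\hbar\C[[\hbar^2]])$. We
say that $\Sigma$ is {\em quantisable} if this class vanishes. A choice
of the $g_{ij}$ that is a cocycle is then called a {\em lift}. A lift is
an even gluing datum, and two lifts differ by a cocycle of constants.
This is the one-dimensional case of the quantisation of Lagrangian
submanifolds; see \cite{DS}, \cite{BGKP}.

We turn to free bosons. At each point of $P$ choose a coordinate $z$
vanishing there, and a current
\[
 J(z)=\sum_{m\neq0}\alpha_mz^{-m-1}dz,\qquad
 [\alpha_m,\alpha_n]=m\delta_{m+n,0}.
\]
Currents at different points commute, and we suppress the label of the
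point. The Fock space $\calF$ consists of polynomials in the
$\alpha_{-m}$, $m>0$, applied to the vacuum $\ket0$. Put
\[
 V(z,w)=\frac{\sqrt{dz}\sqrt{dw}}{z-w}\,\nor{\exp\int_w^zJ},\qquad
 V^\circ(z,w)=V(z,w)-\frac{\sqrt{dz}\sqrt{dw}}{z-w},
\]
both expanded in powers of $z-w$. For a differential operator $D$ with
Laurent coefficients at $P$ we define
\[
 \rho(D)=-\Res_w\,\bigl(D_zV^\circ(z,w)\bigr)\big|_{z=w}.
\]
This is the standard representation of $W_{1+\infty}$ with central
charge one \cite{DJKM}, \cite{KR}. That is,
$[\rho(D),\rho(D')]-\rho([D,D'])$ is a scalar. Moreover
$\rho(D)\ket0=0$ if $D$ is {\em regular}, that is, has no poles. For a
function $f$ and a vector field $v$,
\begin{equation}\label{low}
\begin{aligned}
 \rho(f)&=-\Res fJ,& [J,\rho(f)]&=df,\\
 \rho(\calL_v)&=-\tfrac12\Res v\,\nor{J^2},\qquad&
 [J,\rho(\calL_v)]&=\calL_vJ .
\end{aligned}
\end{equation}

For $u=e^H\in G$ with Laurent coefficients we put
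$\ket u=e^{\rho(H)}\ket0\in\calF[[\hbar]]$. The Campbell-Hausdorff
formula has the following consequences.
\begin{itemize}
\item[(a)] $\ket{e^Au}$ is a scalar multiple of $e^{\rho(A)}\ket u$ for
$A\in\frn$.
\item[(b)] $\ket{uw}$ is a scalar multiple of $\ket u$ if $w\in G$ is
regular.
\item[(c)] $\ket u$ is an eigenvector of $\rho(uDu^{-1})$ if $D$ is
regular.
\end{itemize}

\section{Construction of the partition function}
\label{sec:Z}

To a gluing datum $g_{ij}$ on a cover $\{U_i\}$ we attach a function
$Z(\theta)$ of a differential $\theta$ by the following procedure.
\begin{itemize}
\item (Step 0) Choose a non-empty finite set $P\subset\Sigma$ and local
coordinates at its points.
\item (Step 1) Find sections $u_i$ of $G$ over $U_i$, with poles only in
$P$, such that $g_{ij}=u_i^{-1}u_j$. Near each point of $P$ take one of
them, call it $u$, and put $H=\log u$.
\item (Step 2) Let $\theta$ be a Laurent differential at the points of
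$P$. With $B_{ab}=\int_{w_a}^{z_a}\int_{w_b}^{z_b}B$, put
\begin{equation}\label{Ck}
 C_k=\prod_{a=1}^k\frac{\exp\int_{w_a}^{z_a}\theta}{E(z_a,w_a)}
 \sum_\Gamma\prod_{\{a,b\}\in\Gamma}\bigl(e^{B_{ab}}-1\bigr)
 -\delta_{k,1}\frac{\sqrt{dz_1}\sqrt{dw_1}}{z_1-w_1}.
\end{equation}
Here $\Gamma$ runs over the connected simple graphs on $\{1,\dots,k\}$.
This is a power series in the differences $z_a-w_a$.
\item (Step 3) Define
\begin{equation}\label{graph}
 \log Z(\theta)=\sum_{k\geq1}\frac{(-1)^k}{k!}
 \Res_{w_1}\cdots\Res_{w_k}
 \bigl(H_{z_1}\cdots H_{z_k}C_k\bigr)\big|_{z_a=w_a},
\end{equation}
where the residue in $w_k$ is taken first.
\end{itemize}
We write $\der_{\theta'}$ for the derivative with respect to $\theta$ in
the direction $\theta'$. The symbol $\const$ stands for a quantity that
does not depend on $\theta$.

\begin{thm}\label{thm:Z}
Step 1 can always be carried out, with $u_i$ even if the datum is even.
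The function $Z$ has the following properties.

(i) The coefficient of $\hbar^m$ in $\log Z(\theta)$ is a finite sum,
and is a polynomial in $\theta$ of degree at most $m+2$. If $H$ is even,
only degrees congruent to $m$ modulo $2$ occur.

(ii) For $\theta$ holomorphic on $\Sigma$, the function $Z(\theta)$
depends, up to a constant factor, only on the class of $g_{ij}$ in
$H^1(\Sigma,G)$.

(iii) If a change of cycles replaces $B$ by
$B+\sum\kappa_{kl}\varpi_k\varpi_l$, then $Z$ is replaced by
$\exp\bigl(\frac12\sum\kappa_{kl}\der_{\varpi_k}\der_{\varpi_l}\bigr)Z$.

(iv) Let $c_{ij}\in\hbar\C[[\hbar]]$ be a cocycle of constants. If
$g_{ij}$ is multiplied by $e^{c_{ij}}$, then for $\theta$ holomorphic on
$\Sigma$ the function $Z(\theta)$ is replaced by
$\const\cdot e^{\ell(\theta)}Z(\theta-\theta_\mu)$. The vector $\mu$ and
the linear form $\ell$ depend linearly on the class of $c_{ij}$.
\end{thm}

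Property (iii) is the integrated form of the holomorphic anomaly
equation; compare \cite{EMO}. We devote the remainder of the section to
the proof.

The sheaf $\calD_k$ is an iterated extension of line bundles, so
$H^1(\Sigma,\calD_k(*P))=0$. Suppose that Step 1 is solved modulo
$\hbar^m$. The error at order $\hbar^m$ is an additive cocycle with
values in $\calD_{m+1}(*P)$, hence a coboundary, and it can be removed.
For an even datum we take the even part of the correction. This proves
the first assertion.

Since $H=O(\hbar)$, only $k\leq m$ contributes to the coefficient of
$\hbar^m$. Expand the exponentials in \eqref{Ck}. A term is a connected
multigraph with $k$ vertices, $e\geq k-1$ edges $B_{ab}$ and $n$ legs
$\int\theta$. Each leg and each end of an edge at the vertex $a$
contributes a factor $z_a-w_a$. The coefficient of $\hbar^{m_a}$ in $H$
has order at most $m_a+1$, and $1/E$ has a simple pole. So the term
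vanishes unless the valence of $a$ is at most $m_a+2$. Summing over $a$
gives $n+2e\leq m+2k$, and therefore $n\leq m+2$.

The exchange of $z_a$ and $w_a$ for all $a$ turns $C_k(\theta)$ into
$(-1)^kC_k(-\theta)$. Under the residue, an operator acting on $w_a$ may
be replaced by its adjoint acting on $z_a$. If $H$ is even, it follows
that \eqref{graph} is invariant under
$(\theta,\hbar)\mapsto(-\theta,-\hbar)$. This proves (i).

For the other statements we write $Z$ as a matrix element. Let
$\sum\beta_{mn}z^{m-1}w^{n-1}dz\,dw$ be the regular part of $B$ at
$P\times P$. For $\theta=d\Phi$ regular at $P$ define a linear form on
$\calF$ by
\begin{equation}\label{block}
 \bra\theta=\bra0\exp\Bigl(\Res\Phi J
 +\frac12\sum_{m,n>0}\beta_{mn}\frac{\alpha_m\alpha_n}{mn}\Bigr).
\end{equation}
Let $\eta_m$ be the normalised differential with principal part
$z^{-m-1}dz$, and put $\calJ=\sum_{m>0}\eta_m\alpha_m$. Moving the
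creation operators to the left, we obtain
\begin{gather}
 \bra\theta J(q)=\bra\theta\bigl(\theta(q)+\calJ(q)\bigr),\qquad
 \bra\theta\calJ(q)=\der_{B(q,\cdot)}\bra\theta,\label{braJ}\\
 \bra\theta V(z,w)=\frac1{E(z,w)}\bra\theta\exp\int_w^z(\theta+\calJ).
 \label{braV}
\end{gather}
The factor $1/E$ comes from \eqref{E}. Iterating, we get Wick's formula
\[
 \bra\theta V(z_1,w_1)\cdots V(z_k,w_k)\ket0
 =\prod_a\frac{\exp\int_{w_a}^{z_a}\theta}{E(z_a,w_a)}
 \prod_{a<b}e^{B_{ab}},
\]
expanded for $|w_1|\gg\dots\gg|w_k|$. Write $e^{B_{ab}}=1+(e^{B_{ab}}-1)$
and decompose the resulting graphs into connected components. The
passage from $V$ to $V^\circ$ affects isolated vertices only, and the
order of the residues matters only within a component. The exponential
formula therefore gives
\begin{equation}\label{ZF}
 Z(\theta)=\bra\theta u\rangle .
\end{equation}

We prove (ii). The local coordinates enter \eqref{graph} only through
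the subtracted term in $C_1$, which contributes a constant. If $g_{ij}$
is replaced by an equivalent cocycle, or another index $i$ is used near
a point of $P$, then $u$ is multiplied on the right by a regular
element. By (b) this changes \eqref{ZF} by a constant factor. For the
same reason we may add points to $P$. Two solutions of Step 1 differ by
left multiplication by $e^A$, where $A$ is a global section of $\frn$
with poles in $P$. By (a) and Lemma~\ref{lem:Ward} below, this also
changes \eqref{ZF} by a constant factor.

Statement (iii) follows from \eqref{block}, because
$\der_{d\Phi}\bra\theta=\bra\theta\Res\Phi J$.

For (iv), let $\Phi$ be regular at $P$ and let $\Phi_0$ be a local
primitive of a normalised differential, both of order $\hbar$. Equations
\eqref{block}, \eqref{braJ} and \eqref{bilinear} give
\begin{equation}\label{heis}
 \bra\theta e^{\rho(\Phi)}=\bra{\theta-d\Phi},\qquad
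 \bra\theta e^{\rho(\Phi_0)}=e^{-\Res\Phi_0\theta}\bra\theta .
\end{equation}
There is a differential of the second kind, with poles in $P$, whose
local primitives satisfy $\Phi_j-\Phi_i=c_{ij}$. Then $e^{\Phi_i}u_i$
solves Step 1 for the new datum. Write this differential as the sum of
some $\theta_\mu$ and a normalised one, and apply \eqref{heis}. The
proof of the theorem is complete once the following lemma is proved.

\begin{lem}\label{lem:Ward}
Let $\theta$ be holomorphic on $\Sigma$, and let $D$ be a meromorphic
differential operator on $\Sigma$ with poles only in $P$. Then
$\bra\theta\rho(D)=\kappa(D)\bra\theta$, where the number $\kappa(D)$
does not depend on $\theta$.
\end{lem}

\begin{proof}
For $\psi\in\calF$, equation \eqref{braV} gives
\begin{multline*}
 \bra\theta V^\circ(z,w)\ket\psi
 =\frac1{E(z,w)}\bra\theta
 \Bigl(\exp\int_w^z(\theta+\calJ)-1\Bigr)\ket\psi\\
 +\Bigl(\frac1{E(z,w)}-\frac{\sqrt{dz}\sqrt{dw}}{z-w}\Bigr)
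 \bra\theta\psi\rangle .
\end{multline*}
The first term is defined along the whole diagonal of $\Sigma\setminus P$
and has no pole on $z=w$. Applying $D_z$ and putting $z=w$, we obtain a
meromorphic differential on $\Sigma$ with poles only in $P$. The sum of
its residues is zero. The second term contributes
$\kappa(D)\bra\theta\psi\rangle$.
\end{proof}

\section{Free energies of a curve in a symplectic surface}
\label{sec:F}

Let $\Sigma\subset S$ be a smooth compact curve of genus $\gamma\geq1$.
Its deformations $\Sigma_b$ in $S$ are parametrised by a small polydisc
$\calB$ of dimension $\gamma$, with $\Sigma_0=\Sigma$ \cite{KS},
\cite{CNST}. The symplectic form identifies a tangent vector $\delta$ at
$b$ with a holomorphic differential $\theta_\delta$ on $\Sigma_b$.
Locally $\theta_\delta$ is the variation of $y_i\,dx_i$ at fixed $x_i$.
The {\em special coordinates} $a_l$ on $\calB$ are defined by
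$\theta_\delta=\sum_l(\delta a_l)\varpi_l$.

\begin{thm}\label{thm:F}
Let $\calA$ be an even quantisation of $S$ for which $\Sigma$ is
quantisable, and fix a lift. It extends to lifts for all the $\Sigma_b$,
with partition functions $Z_b$, in such a way that the following holds.
There are holomorphic functions $F_0,F_1,F_2,\dots$ on $\calB$ such that,
at every $b$,
\begin{gather}
 \log Z_b(\theta_\nu)=\const+\sum_{\substack{n\geq1\\2g-2+n>0}}
 \frac{\hbar^{2g-2+n}}{n!}
 \Bigl(\sum_l\nu_l\frac{\der}{\der a_l}\Bigr)^nF_g(b),\label{taylor}\\
 \frac{\der^2F_0}{\der a_k\der a_l}=\oint_{\frB_k}\varpi_l .\label{prep}
\end{gather}
The $F_g$ are unique up to additive constants, and $F_0$ is unique up to
an affine function of $a$. A change of the lift replaces
$F=\sum\hbar^{2g-2}F_g$ by $F(a+c)$ plus an affine function of $a$,
where $c\in\hbar^2\C[[\hbar^2]]^\gamma$.
\end{thm}

\begin{rem}\label{rem:K3}
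A K3 surface has no regular foliation, since Bott's vanishing theorem
would force $c_2(S)=0$. It does have even quantisations for which a
given smooth curve is quantisable. Indeed, in the usual obstruction
theory \cite{BK}, the gluing maps can be extended to order $\hbar^{2k}$
if a class in $H^2(S,\Omega^1_{\mathrm{cl}})$ vanishes. The extensions
are then parametrised by $H^1(S,\Omega^1_{\mathrm{cl}})$. The sequence
$0\to\C\to\calO\to\Omega^1_{\mathrm{cl}}\to0$ shows that the first group
is zero and that the second is $H^{2,0}\oplus H^{1,1}$. Changing the
extension by $\beta$ changes the class of $\Sigma$ by
$\pm\hbar^{2k-1}\beta|_\Sigma$ and higher terms. A K\"ahler class does
not vanish on $\Sigma$, so the class of $\Sigma$ can be killed order by
order. The proof below shows that this class is locally constant in
families. Hence the theorem applies at every smooth member of the linear
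system $|\Sigma|$.
\end{rem}

The proof of Theorem~\ref{thm:F} has three parts. We extend the lift,
compute the variation of the two factors in \eqref{ZF}, and compare
coefficients.

\medskip
{\em Extension of the lift.}
In the $i$-th chart $\Sigma_b$ is a graph
$y_i=\der\varphi_i(x_i,b)/\der x_i$. The maps $\iota_i$ depend
holomorphically on $b$. Choose even $g_{ij}$ that depend holomorphically
on $b$ and equal the given lift at $b=0$. For a vector field $\delta$ on
$\calB$, let $\delta_i$ be the derivative at fixed $x_i$, and put
\[
 \nabla_i=\delta_i+\hbar^{-1}\Phi_i,\qquad \Phi_i=\delta_i\varphi_i .
\]
Note that $d\Phi_i=\theta_\delta$. At each $b$ the map
$f\mapsto[\nabla_i,\iota_i(f)]$ is a derivation from $\calA$ to $\calR$.
It kills $y_i$ and the functions of $x_i$, by \eqref{iota}. It lowers
the $\frm$-adic order by at most one. Hence it is zero.

Thus $\nabla_i$ and $g_{ij}\nabla_jg_{ij}^{-1}$ both commute with
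$\iota_i(\calA)$. Their difference is a differential operator along
$\Sigma_b$ that commutes with $\iota_i(x_i)$ and $\iota_i(y_i)$, so it
is a scalar. Both connections are flat, so this scalar, as a function of
$\delta$, is a closed $1$-form on $\calB$. Extend $\dagger$ by
$\delta_i^\dagger=-\delta_i$. Then $\nabla_i^\dagger=-\nabla_i$ and
$g_{ij}^\dagger=g_{ij}^{-1}$, so the $1$-form is odd in $\hbar$. We
remove its positive powers of $\hbar$ by multiplying $g_{ij}$ by a
function of $b$ equal to $1$ at $b=0$. This leaves
\begin{equation}\label{nabla}
 \nabla_i-g_{ij}\nabla_jg_{ij}^{-1}=\hbar^{-1}(\Phi_i-\Phi_j).
\end{equation}
Summing \eqref{nabla} around a triple intersection shows that the
constant $g_{ij}g_{jk}g_{ki}$ does not depend on $b$. It is therefore
$1$, and we have a lift for every $b$.

\medskip
{\em Variation of the partition function.}
Let $P$ consist of one point $p$, at which $x_1$ has a fixed value. We
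use $z=x_1-x_1(p)$ as the coordinate and write $\delta$, $\Phi$ for
$\delta_1$, $\Phi_1$. The vanishing of $H^1$ used in Step 1 holds for
the family over the polydisc. So the $u_i$ can be chosen holomorphic in
$b$. For the same reason $\delta$ lifts to a vector field $\tilde\delta$
on the total space of the family with poles only at $p$. Near $p$ it
acts as $\delta+\calL_v$ for a meromorphic vector field $v$.

By \eqref{nabla}, the operator $u_i\nabla_iu_i^{-1}-\hbar^{-1}\Phi_i$
does not depend on $i$. Hence it equals $\tilde\delta+D$, where $D$ is a
series in $\hbar$ of global differential operators on $\Sigma_b$ with
poles only at $p$. Near $p$ this identity reads
\[
 (\delta u)u^{-1}=\hbar^{-1}u\Phi u^{-1}-\calL_v-D-\hbar^{-1}\Phi .
\]
Up to a scalar multiple of $\ket u$, the derivative of $\ket u$ is
$\rho((\delta u)u^{-1})\ket u$. Since $\Phi$ is regular, (c) gives
\begin{equation}\label{dket}
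 \delta\ket u=\bigl(\const-\rho(\calL_v)-\rho(D)
 -\hbar^{-1}\rho(\Phi)\bigr)\ket u .
\end{equation}

Next we differentiate $\bra{\theta_\nu}$ at fixed $\nu$. We claim that
\begin{equation}\label{dbra}
 \delta\bra{\theta_\nu}=\bra{\theta_\nu}
 \Bigl(\rho(\calL_v)+\frac12\Res v\,\theta_\nu^2+\const\Bigr).
\end{equation}
Put $\lambda=\delta\bra{\theta_\nu}-\bra{\theta_\nu}\rho(\calL_v)$ and
$\Omega_\psi=\bra{\theta_\nu}J\ket\psi$ for $\psi\in\calF$. By
\eqref{braJ}, $\Omega_\psi$ is a global meromorphic differential with
$\frA$-periods $2\pi i\nu_l\bra{\theta_\nu}\psi\rangle$. By \eqref{low},
\[
 \lambda(J\psi)=(\delta+\calL_v)\Omega_\psi-\Omega_{\rho(\calL_v)\psi}.
\]
The first term is the Lie derivative of $\Omega_\psi$ along
$\tilde\delta$. So $\lambda(J\psi)$ is a global differential with a pole
only at $p$ and with $\frA$-periods $2\pi i\nu_l\lambda(\psi)$. Comparing
principal parts and periods, we get
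$\lambda(J\psi)=\lambda((\theta_\nu+\calJ)\psi)$. This relation
expresses $\lambda(\alpha_{-m}\psi)$ through values of $\lambda$ on
vectors of lower degree, and $\bra{\theta_\nu}$ satisfies it too. Hence
$\lambda=\lambda(\ket0)\bra{\theta_\nu}$. Finally
\[
 \lambda(\ket0)=\tfrac12\Res v\,\bra{\theta_\nu}\nor{J^2}\ket0
 =\tfrac12\Res v\,\theta_\nu^2+\const,
\]
which proves \eqref{dbra}.

When we combine \eqref{dket} and \eqref{dbra}, the terms
$\rho(\calL_v)$ cancel. The term $\rho(D)$ acts by a constant, by
Lemma~\ref{lem:Ward}, and $-\rho(\Phi)$ acts on $\bra\theta$ as
$\der_{\theta_\delta}$. Therefore
\begin{equation}\label{var}
 \delta\log Z_b(\theta_\nu)
 =\hbar^{-1}\der_{\theta_\delta}\log Z_b(\theta_\nu)
 +\frac12\Res v\,\theta_\nu^2+\const .
\end{equation}

\medskip
{\em Comparison of coefficients.}
By Theorem~\ref{thm:Z} (i) we can write
\[
 \log Z_b(\theta_\nu)=\const+\sum_{\substack{n\geq1\\2g-2+n>0}}
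 \frac{\hbar^{2g-2+n}}{n!}F_{g,n}(\nu,\dots,\nu),
\]
where $g\geq0$ is an integer and $F_{g,n}$ is a symmetric tensor
depending holomorphically on $b$. The positive powers of $\hbar$ in
\eqref{var} give
\begin{equation}\label{chain}
 \delta F_{g,n}=F_{g,n+1}(\delta a,\,\cdot\,,\dots,\,\cdot\,).
\end{equation}
The power $\hbar^0$ gives $F_{0,3}(\delta a,\nu,\nu)=-\Res v\theta_\nu^2$.
Put $F_{0,2}(\nu,\nu)=\sum_l\nu_l\oint_{\frB_l}\theta_\nu$. The Lie
derivative of $\theta_\nu$ along $\tilde\delta$ is normalised and has
the principal part of $d(v\theta_\nu)$. Integrating \eqref{bilinear}
over the $\frB$-cycles, we obtain
\[
 \delta F_{0,2}(\nu,\nu)=\Res\,d(v\theta_\nu)\int\theta_\nu
 =-\Res v\theta_\nu^2 .
\]
So \eqref{chain} holds for $(g,n)=(0,2)$ as well.

Since the tensors are symmetric, \eqref{chain} shows that $F_{g,1}$ is
the differential of a function $F_g$ for $g\geq1$, and that $F_{0,2}$ is
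the Hessian of a function $F_0$. It also shows that every $F_{g,n}$ is
the $n$-th derivative of $F_g$. This proves \eqref{taylor} and
\eqref{prep}, and uniqueness is clear. The last assertion follows from
Theorem~\ref{thm:Z} (iv) at $b=0$, with $c=-\hbar\mu$. \qed

\section{Relation to topological recursion}
\label{sec:TR}

Suppose that at each point of $P$ we are given holomorphic or formal
functions $x$ and $y$ such that $dx$ has a simple zero and $dy\neq0$.
Let $\sigma$ be the local involution preserving $x$. Topological
recursion \cite{EO}, with signs as in \cite{BEG}, starts from
$\omega_{0,1}=y\,dx$ and $\omega_{0,2}=B$ and puts
\begin{gather}
 \omega_{g,n+1}(q,I)=\Res_z
 \frac{\frac12\int_{\sigma z}^zB(q,\cdot)}{(y(z)-y(\sigma z))\,dx(z)}
 \,Q_{g,n}(z;I),\label{TR}\\
 Q_{g,n}=\omega_{g-1,n+2}(z,\sigma z,I)
 +\sideset{}{'}\sum_{\substack{g_1+g_2=g\\I_1\sqcup I_2=I}}
 \omega_{g_1,|I_1|+1}(z,I_1)\,\omega_{g_2,|I_2|+1}(\sigma z,I_2).\notag
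\end{gather}
The prime excludes the terms containing $\omega_{0,1}$.

To these data we attach a gluing operator, the Fourier transform along
the curve. Write $x=\chi(y)$ and define
\begin{equation}\label{fourier}
 u_{x,y}\bigl(f\sqrt{dy}\bigr)=\frac{\sqrt{dx}}{\sqrt{2\pi\hbar}}
 \int\exp\Bigl(\frac1\hbar\int_y^{y'}\bigl(\chi(y)-\chi(s)\bigr)ds\Bigr)
 f(y')\,dy',
\end{equation}
by formal Gaussian expansion at $y'=y$. Then $u_{x,y}=1+O(\hbar)$. Its
coefficients are differential operators whose coefficients are universal
polynomials in $1/\chi'$ and the derivatives of $\chi$. Differentiation
under the integral sign and integration by parts give
\begin{equation}\label{intertwine}
 u_{x,y}\,(x-\hbar\der_y)\,u_{x,y}^{-1}=x,\qquad
 u_{x,y}\,y\,u_{x,y}^{-1}=y+\hbar\der_x .
\end{equation}
Where $dx\neq0$, the two maps \eqref{iota} for the Moyal charts $(y,-x)$
and $(x,y)$ are related by an even $g\in G$. By \eqref{intertwine},
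$g^{-1}u_{x,y}$ commutes with $y$ and $x-\hbar\der_y$, so it is a
constant. After division by a constant, $u_{x,y}$ is therefore an even
element of $G$ with poles at $P$. By universality this also holds for
formal $y$. Let $Z_{x,y}$ be the function \eqref{graph} for $u=u_{x,y}$.

\begin{thm}\label{thm:TR}
For $n\geq1$,
\begin{equation}\label{corr}
 \der_{B(q_1,\cdot)}\cdots\der_{B(q_n,\cdot)}\log Z_{x,y}\big|_{\theta=0}
 =\sum_{g:\ 2g-2+n>0}\hbar^{2g-2+n}\omega_{g,n}(q_1,\dots,q_n).
\end{equation}
\end{thm}

A foliation of $S$ defines an even quantisation. Take Darboux charts in
which $x_i$ is constant on the leaves. They are related by maps
$\tilde x=h(x)$, $\tilde y=(y+\psi'(x))/h'(x)$. Regard symbols as Weyl
symbols of operators on half-densities in $x$, and glue them by this
change of variable and by conjugation with $e^{\psi/\hbar}$. These gluing
maps fix the functions that are at most linear in $y$.

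\begin{cor}\label{cor:fol}
Let a foliation be given near $\Sigma\subset S$, with only simple
tangencies to $\Sigma$. Then $\Sigma$ is quantisable for the associated
quantisation and has a distinguished lift. For $n\geq1$ and $2g-2+n>0$,
the functions of Theorem~\ref{thm:F} satisfy
\begin{equation}\label{periods}
 \frac{\der^nF_g}{\der a_{l_1}\cdots\der a_{l_n}}(0)
 =\oint_{\frB_{l_1}}\cdots\oint_{\frB_{l_n}}\omega_{g,n}.
\end{equation}
\end{cor}

By the variational formula of \cite{EO}, the right hand sides are the
Taylor coefficients of the Eynard-Orantin free energies. Hence two
foliations with isomorphic even quantisations have the same free
energies, up to the ambiguities listed in Theorem~\ref{thm:F}.

The next theorem says that topological recursion also computes every
other partition function.

\begin{thm}\label{thm:univ}
Let $Z$ be the partition function of an even gluing datum, and let
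$N\geq1$. Let $P$ be any set of more than $2\gamma(N+2)$ points, and put
$x=z^2/2$ for any local coordinates $z$ at $P$. Then there are formal
functions $y$ with $dy\neq0$ at $P$, differentials
$\theta'\in\hbar\C[[z,\hbar^2]]dz$ at $P$, and a linear form $\ell$ with
coefficients in $\hbar\C[[\hbar^2]]$, such that
\[
 \log Z(\theta)\equiv\const+\ell(\theta)+\log Z_{x,y}(\theta+\theta')
 \pmod{\hbar^{N+1}}
\]
for all $\theta$ holomorphic on $\Sigma$.
\end{thm}

We prove the three statements in turn.

\begin{proof}[Proof of Theorem~\ref{thm:TR}]
Write $u=u_{x,y}$ and work at one point of $P$. We may assume that
$x=z^2/2$, so that $\sigma z=-z$. Put
\[
 W=J+\hbar^{-1}y\,dx=\sum_m\tilde\alpha_mz^{-m-1}dz .
\]
The $\tilde\alpha_m$ have the same commutators as the $\alpha_m$, and
$\tilde\alpha_m=\alpha_m$ for $m\geq0$, where $\alpha_0=0$.

For $k\geq0$ the operators $(x-\hbar\der_y)^k$ and
$(x-\hbar\der_y)^ky$ are regular. By (c) and \eqref{intertwine},
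$\ket u$ is an eigenvector of $\rho(x^k)$ and of
$\rho(x^k(y+\hbar\der_x))$. The operator $x^k\der_x$ differs from the
Lie derivative along $x^kd/dx$ by a multiple of $x^{k-1}$. So
\eqref{low} shows that $\ket u$ is an eigenvector of
\[
 \alpha_{2k}\quad(k\geq1),\qquad
 T_n=\frac12\sum_{m+m'=2n}\nor{\tilde\alpha_m\tilde\alpha_{m'}}
 \quad(n\geq-1).
\]
A commutator of two such operators kills $\ket u$. From
$[T_0,\alpha_{2k}]=-2k\alpha_{2k}$ we get $\alpha_{2k}\ket u=0$. Then
the terms of $T_n$ with even $m$ and $m'$ kill $\ket u$, because one of
the two indices is non-negative. Hence $\ket u$ is an eigenvector of
\[
 L_n=\frac14\sum_{\substack{m+m'=2n\\ m,m'\ \mathrm{odd}}}
 \nor{\tilde\alpha_m\tilde\alpha_{m'}}+\frac{\delta_{n,0}}{16}
 \qquad(n\geq-1).
\]
These are the Virasoro operators of a twisted boson, and
$[L_m,L_n]=(m-n)L_{m+n}$ for $m,n\geq-1$. Each of them is a multiple of
a commutator, so $L_n\ket u=0$.

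Now $W(z)W(\sigma z)=\nor{W(z)W(\sigma z)}-dz^2/4z^2$. The odd powers of
$z$ cancel in this product. The coefficient of $z^{-2n-2}dz^2$ is
$-4L_n$ plus terms with two even indices. We conclude that
\begin{equation}\label{loop}
 \bigl(W(z)+W(\sigma z)\bigr)\ket u=O(z)\,dz,\qquad
 W(z)W(\sigma z)\ket u=O(z^2)\,dz^2 .
\end{equation}

By Theorem~\ref{thm:Z} (i), the left hand side of \eqref{corr} has an
expansion of the stated form. Let $\omega_{g,n}$ denote its coefficients
for the moment. They are symmetric, and by \eqref{braJ} they are
normalised in each variable. Also by \eqref{braJ},
\begin{align*}
 \bra\theta W(z)\ket u/Z&=\Omega(z)
 :=\hbar^{-1}y\,dx+\theta(z)+\der_{B(z,\cdot)}\log Z,\\
 \bra\theta W(z)W(z')\ket u/Z&=\Omega(z)\Omega(z')+B(z,z')
 +\der_{B(z,\cdot)}\der_{B(z',\cdot)}\log Z .
\end{align*}
Apply $\bra\theta/Z$ to \eqref{loop}, differentiate in the directions
$B(q,\cdot)$ for $q\in I$, put $\theta=0$ and expand in $\hbar$. With
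$\omega=\omega_{g,n+1}(\,\cdot\,,I)$ and $2g-1+n>0$, the result is
\begin{gather*}
 \omega(z)+\omega(\sigma z)=O(z)\,dz,\\
 Q_{g,n}+\omega_{0,1}(z)\,\omega(\sigma z)
 +\omega_{0,1}(\sigma z)\,\omega(z)=O(z^2)\,dz^2 .
\end{gather*}
These are the loop equations, and they imply \eqref{TR} in the usual way
\cite{BS}. Namely, $\omega_{0,1}(z)=O(z)dz$, and
$\omega_{0,1}(z)-\omega_{0,1}(\sigma z)$ has exactly a double zero. So
$\omega(z)$ has the same principal part as
$Q_{g,n}/(\omega_{0,1}(z)-\omega_{0,1}(\sigma z))$. This differential is
odd under $\sigma$, and \eqref{bilinear} gives \eqref{TR}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fol}]
Let $P$ be the set of tangency points. Off $P$ we use charts in which
$x_i$ is constant on the leaves. The formula \eqref{iota} is covariant
under the gluing maps of these charts, so the $\iota_i$ agree and we can
take $g_{ij}=1$. At a point of $P$ we use the chart $(y,-x)$. By
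\eqref{intertwine} the transition on the punctured disc is $u_{x,y}$.
This is the distinguished lift, and its partition function is $Z_{x,y}$.
Integrate \eqref{corr} over $\frB$-cycles and compare with
\eqref{taylor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Take an even solution $u$ of Step 1 and put $X=u^{-1}xu$ near $P$. It is
an element of $\calR$ with poles, and it is fixed by $\dagger$. By
Theorem~\ref{thm:Z} (ii) we may multiply $u$ on the left by
$\exp(\hbar^mA)$, where $A$ is a global section of $\calD_{m+1}(*P)$.
This changes $X$ by $-\hbar^m[A,x]+O(\hbar^{m+1})$.

We first use this freedom to make $X$ regular modulo $\hbar^{N+1}$. Let
$T$ be the tangent bundle of $\Sigma$. If $A$ has order $k+1$ and symbol
$s$, then $[A,x]$ has order $k$ and symbol $(k+1)s\,dx$. To prescribe
the principal part of $s\,dx$ at $P$ is to prescribe $s$ up to simple
poles. The obstruction lies in $H^1(\Sigma,T^{k+1}(P))$, which vanishes
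for $k\leq N$ by the assumption on $P$. Every global meromorphic symbol
with poles in $P$ is the symbol of a global operator. So, by descending
induction on $k$, we can remove the poles of the coefficient of
$\hbar^m$ in $X$, successively for $m=1,\dots,N$. Taking the even part
of $\hbar^mA$ keeps $u$ even.

The coefficient of $\hbar$ in $X$ is skew-adjoint, so it equals
$-\calL_v$ for a regular vector field $v$. At the step $m=1$ we can
still add to $s$ any section of $T^2(P)$. This line bundle is globally
generated. Hence we can arrange that $v\neq0$ at every point of $P$.

Next we bring $X$ to a normal form. Let $X^\circ$ be its truncation at
order $\hbar^N$. Over the formal disc, $\calR$ consists of the power
series in $z$, $\hbar\der_z$ and $\hbar$. Give these the degrees $1$,
$1$ and $2$. Then $X^\circ=-v(0)\hbar\der_z+\cdots$, where the dots have
degree at least two. The map $Y\mapsto\hbar^{-1}[Y,X^\circ]$ is $v(0)$
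times the derivative in $z$, plus terms that do not lower the degree.
So the equation $[Y,X^\circ]=\hbar$ can be solved degree by degree with
$Y=z/v(0)+\cdots$. Averaging, we may assume that $Y^\dagger=Y$.

Let $y$ be $Y$ modulo $\frm$. It is a formal coordinate, and we write
$x=\chi(y)$. Apply Lemma~\ref{lem:local}, in the coordinate $y$, to
$U=Y$ and $V=\chi(Y)-X^\circ$. We obtain a regular even $w\in G$ with
$X^\circ=w(x-\hbar\der_y)w^{-1}$.

By \eqref{intertwine}, the even element $uw\,u_{x,y}^{-1}$ commutes with
$x$ modulo $\hbar^{N+1}$. Hence its logarithm is, modulo $\hbar^{N+1}$,
a function $f\in\hbar\C((z))[[\hbar^2]]$. By (a) and (b),
\[
 Z(\theta)\equiv\const\cdot\bra\theta e^{\rho(f)}\ket{u_{x,y}}
 \pmod{\hbar^{N+1}}.
\]
Write $f=\Phi_0-\Phi$, where $\Phi_0$ is a primitive of a normalised
differential and $\Phi$ is regular. Then \eqref{heis} gives the
assertion with $\theta'=d\Phi$ and $\ell(\theta)=-\Res\Phi_0\theta$.
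\end{proof}

\section{Tau function of the general solution}
\label{sec:KP}

In this section we follow the notation of \cite{TT}. Thus $x$ is the
spatial variable, $z$ is the spectral parameter, and
$\zeta=\sum t_nz^n$. Solutions of the $\hbar$-dependent KP hierarchy are
formal power series in $x$ and $t$. We omit the factor
$z^{\alpha/\hbar}$ from the wave function $\Psi$. A solution is
determined by its point $\calW$ of the Sato Grassmannian, which is
spanned by the Taylor coefficients in $x$ of $\Psi(x,0;z)\sqrt{dz}$.

We take for $\Sigma$ the projective line with coordinate $\xi$, and
$P=\{\infty\}$ with local coordinate $1/\xi$. Consider spaces of the form
\begin{equation}\label{sato}
 \calW=e^{s/\hbar}\,u^{-1}\bigl(\C[\xi]\sqrt{d\xi}\bigr),\qquad
 s=-\sum_{n\geq1}v_n\frac{z^{-n}}n .
\end{equation}
Here $\xi=z+O(z^{-1})$, $v_n\in\C[[\hbar]]$, and $u\in G$ has
coefficients in $\C((\xi^{-1}))$. The span of the $u^{-1}\xi^k\sqrt{d\xi}$
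is completed $\hbar$-adically. Let $(z^n)_{\geq0}$ be the polynomial part
of $z^n$ in $\xi$, and write
$(z^n)_{\geq0}=z^n-\sum_{m\geq1}c_{mn}z^{-m}/m$.

\begin{thm}\label{thm:KP}
(i) The space $\calW$ of every solution of the $\hbar$-dependent KP
hierarchy has the form \eqref{sato}.

(ii) The tau function of any space \eqref{sato} is given by
\begin{equation}\label{tau}
 \log\tau=\frac1{\hbar^2}\Bigl(\sum_nv_nt_n
 +\frac12\sum_{m,n}c_{mn}t_mt_n\Bigr)
 +\log Z\Bigl(\frac1\hbar\sum_nt_n\,d(z^n)_{\geq0}\Bigr),
\end{equation}
where $\log Z$ is the graph sum \eqref{graph} for $H=\log u$. If $u$ is
even and the $v_n$ are even in $\hbar$, then only even powers of $\hbar$
occur in $\log\tau$.
\end{thm}

\begin{proof}
(i) By \cite[Proposition 3.1]{TT},
\[
 \Psi(x,0;z)=\exp\hbar^{-1}\Bigl(xz+\sum_{n\geq0}\hbar^nS_n(x,z)\Bigr),
 \qquad S_n\in z^{-1}\C[[x,z^{-1}]].
\]
Put $\xi=z+\der_xS_0(0,z)$ and
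$s=S_0(0,z)+\hbar S_1(0,z)+\frac\hbar2\log(dz/d\xi)$. Then
\[
 e^{-s/\hbar}\Psi\sqrt{dz}=e^{(x\xi+R)/\hbar}\sqrt{d\xi},
\]
where $R$ lies in the ideal $(x,\hbar)^2$ of
$\C((\xi^{-1}))[[x,\hbar]]$.

The elements of $\frn$ are the operators
$A=\hbar^{-1}h(\xi,\hbar\der_\xi)$, with the derivatives on the right
and with $h(\xi,x)$ in the same ideal. Define $R_r$ by
$e^{rA}e^{x\xi/\hbar}=e^{(x\xi+R_r)/\hbar}$. Then $R_0=0$ and
\[
 dR_r/dr=h(\xi,\,x+\der_\xi R_r+\hbar\der_\xi)\cdot1 .
\]
So the part of $R_1$ of degree $d$ in $(x,\hbar)$ equals the same part
of $h$, plus an expression in the parts of $h$ of lower degree. Hence
there is a unique $h$ with $R_1=R$. Taking Taylor coefficients in
$x/\hbar$, we obtain \eqref{sato} with $u=e^{-A}$.

(ii) The factor $e^{s/\hbar}$ multiplies $\tau$ by
$\exp(\hbar^{-2}\sum v_nt_n)$, so we may drop it. By the boson-fermion
correspondence \cite{DJKM}, \cite{KNTY}, the tau function of
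$u^{-1}(\C[\xi]\sqrt{d\xi})$ is
\[
 \tau=\bra0e^{\rho(H)}e^{\rho(\zeta)/\hbar}\ket0,
\]
a series in $\hbar$ and the $t_n/\hbar$. Write $\zeta=\zeta_++\zeta_-$
with $\zeta_+=\sum t_n(z^n)_{\geq0}$. We have $\rho(\zeta_-)\ket0=0$,
$\bra0\rho(\zeta_+)=0$ and
$[\rho(\zeta_-),\rho(\zeta_+)]=\sum c_{mn}t_mt_n$. Therefore
\[
 \tau=\exp\Bigl(\frac1{2\hbar^2}\sum c_{mn}t_mt_n\Bigr)
 \bra0e^{-\rho(\zeta_+)/\hbar}e^{\rho(H)}e^{\rho(\zeta_+)/\hbar}\ket0 .
\]
By \eqref{low}, the conjugation replaces $J$ by $J+d\zeta_+/\hbar$ in
$\rho(H)$. On the projective line $\beta_{mn}=0$. So the Wick expansion
leading to \eqref{ZF} identifies the matrix element with
$Z(d\zeta_+/\hbar)$. The last assertion follows from
Theorem~\ref{thm:Z} (i).
\end{proof}

\begin{rem}
The Riemann-Hilbert data of \cite{TT} enter as follows. Define an
operator $\hat f$ in $z$ by $fe^{xz/\hbar}=\hat fe^{xz/\hbar}$, and
similarly $\hat g$. The Riemann-Hilbert conditions say that $\hat f$ and
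$\hat g$ preserve $z^{\alpha/\hbar}\calW$. For a space \eqref{sato}, this
means that they acquire polynomial coefficients in $\xi$ after
conjugation by $u\,e^{-s/\hbar}z^{-\alpha/\hbar}$. Any $u$ with this
property can be used in \eqref{tau}. No splitting of operators into
positive and negative parts is required.
\end{rem}

\section{Concluding remarks}
\label{sec:end}

The object that carries the $\hbar$-expansion is a class in
$H^1(\Sigma,G)$. A quantised surface, a spectral curve and the
Riemann-Hilbert data of the KP hierarchy are three sources of gluing
operators, and the single formula \eqref{graph} applies to all of them.
The ramification points of topological recursion are one choice of the
set $P$ at which the cocycle is allowed to have poles.

Several things are not settled here. The additive constants in $F_g$
come from the central extension of the algebra of differential
operators, and we have not normalised them. Theorems~\ref{thm:Z} and
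\ref{thm:TR} apply to spectral curves with poles of $x$ and $y$, but
Theorem~\ref{thm:F} is proved only for smooth compact curves in a
symplectic surface. The behaviour of $F_g$ near the singular members of
a linear system on a K3 surface remains to be studied. Finally, formula
\eqref{graph} is closed in terms of $H=\log u$. If a canonical
transformation is given by a pair $(f,g)$, then finding $H$ is still a
computation order by order.

\appendix
\section{Proof of Lemma~\ref{lem:local}}
\label{app:lemma}

Write $V=\hbar C_0+O(\hbar^2)$ with $C_0\in\calD_1$. The relation
$[V,U]=\hbar$ gives $[C_0,z]=1$, so $C_0=\der_z+c(z)$. Since
$V^\dagger=V$, we have $c=0$. Suppose now that, for some $m\geq1$,
\[
 U=z+\hbar^mA+O(\hbar^{m+1}),\qquad
 V=\hbar\der_z+\hbar^{m+1}C+O(\hbar^{m+2}),
\]
with $A\in\calD_m$ and $C\in\calD_{m+1}$. Then $[\der_z,A]+[C,z]=0$.
Write the derivatives on the right and replace $\der_z$ by a variable
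$p$. The last equation becomes $\der A/\der z+\der C/\der p=0$. By the
Poincar\'e lemma there is a polynomial $H(z,p)$ in $p$, of degree at
most $m+1$, with $\der H/\der p=A$ and $\der H/\der z=-C$. The
corresponding operator satisfies
\[
 [H,z]=A,\qquad[H,\der_z]=C .
\]
The operator $-(\hbar^mH)^\dagger$ satisfies the same equations as
$\hbar^mH$, so we may take $\hbar^mH$ even. Conjugating $U$ and $V$ by
$\exp(-\hbar^mH)$ increases $m$ by one. The product of these
exponentials converges $\hbar$-adically and gives $g$. Each step
involves only an integration, so $g$ depends holomorphically on
parameters. An operator commuting with $z$ and $\der_z$ is a constant,
which gives uniqueness.

For the last assertion, apply the above to the images of $z$ and
$\hbar\der_z$. It remains to show that an automorphism $\ph$ fixing
these two elements is the identity. For $f\in\calO$ the element $\ph(f)$
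commutes with $z$, so it lies in $\calO[[\hbar]]$. The first non-zero
coefficient of $f\mapsto\ph(f)-f$ would be a derivation of $\calO$
killing $z$. Writing $f=f(z_0)+(z-z_0)f_1$ shows that such a derivation
vanishes at every point $z_0$. So $\ph$ fixes $\calO$. It preserves
$\frm$, hence is continuous, and so it fixes $\calR$. \qed

\section{Example (Kontsevich model)}
\label{app:ex}

Take $\Sigma=\mathbb P^1$, $x=z^2/2$, $y=z$ and $P=\{0\}$. With
$y'=z+r$, the exponent in \eqref{fourier} is $-(zr^2/2+r^3/6)/\hbar$.
The Gaussian moments $\langle r^{2k}\rangle=(2k-1)!!\,(\hbar/z)^k$ give
\[
 H=\hbar\Bigl(\frac1{2z}\der_z^2-\frac1{2z^2}\der_z+\frac5{24z^3}\Bigr)
 +O(\hbar^2).
\]
Suppressing the differentials, we have
\[
 V^\circ(z,w)=J+\frac{z-w}2\bigl(J'+\nor{J^2}\bigr)
 +\frac{(z-w)^2}6\bigl(J''+3\,\nor{JJ'}+\nor{J^3}\bigr)+\cdots,
\]
with $J$ evaluated at $w$. After integration by parts the terms of
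$\rho(H)$ quadratic in $J$ cancel. The linear terms add up to
$(\frac13-\frac12+\frac5{24})J/z^3$. Thus
\[
 \rho(H)=-\hbar\Res\Bigl(\frac{\nor{J^3}}{6z}+\frac J{24z^3}\Bigr)dz
 +O(\hbar^2).
\]
For $\theta=\sum c_mz^{m-1}dz$ this gives
\[
 \log Z(\theta)=-\hbar\Bigl(\frac{c_1^3}6+\frac{c_3}{24}\Bigr)
 +O(\hbar^2).
\]
We recognise the intersection numbers $\langle\tau_0^3\rangle=1$ and
$\langle\tau_1\rangle=1/24$. Equation \eqref{corr} yields
\[
 \omega_{0,3}=-\frac{dz_1dz_2dz_3}{z_1^2z_2^2z_3^2},\qquad
 \omega_{1,1}=-\frac{dz}{8z^4},
\]
which are the values obtained directly from \eqref{TR}.

\end{document}
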